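# The Caccetta–Häggkvist conjecture for large girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $r_0$ such that, for all $r\ge r_0$ and all $n$, every $n$-vertex digraph with minimum outdegree at least $n/r$ has a directed cycle of length at most $r$. We deduce this from a sharp lower bound on the number of non-adjacent pairs in a digraph with given girth and minimum outdegree.

## 1. Introduction

Digraphs have no loops or parallel arcs, and all paths and cycles are directed. A digraph is *$r$-free* if it has no cycle of length at most $r$. In 1978 Caccetta and Häggkvist [5] conjectured that an $r$-free digraph with $n$ vertices and minimum outdegree $d$ satisfies $n\ge rd+1$. Behzad, Chartrand and Wall [2] had conjectured this for regular digraphs in 1970.

**Previous results.** The conjecture is known for $d\le5$ [5, 11, 13], for $d\le\sqrt{n/2}$ [17], and for vertex-transitive digraphs [10]. Chvátal and Szemerédi [7] proved that there is always a cycle of length at most $n/d+2500$. Nishimura [14] lowered the constant to $304$, and Shen [18] proved the best known bound, $\lceil n/d\rceil+73$. For $r=3$, outdegree $0.3465n$ forces a short cycle [12].

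The recent proof of Seymour's second neighbourhood conjecture [15, 4] settles $r=3$ when the indegrees are also at least $n/3$. For larger $r$ even this weaker form has remained open (see [9]). To our knowledge, the conjecture itself was not known for any $r\ge3$.

**New results.** We prove the conjecture for all but finitely many $r$.

**Theorem 1.** *There is $r_0$ such that for every integer $r\ge r_0$, every digraph on $n\ge1$ vertices with minimum outdegree at least $n/r$ has a cycle of length at most $r$.*

In particular, the Behzad–Chartrand–Wall conjecture holds for all large girths.

Let $\gamma(G)$ be the number of unordered non-adjacent pairs in $G$. Chudnovsky, Seymour and Sullivan [6] and Fox, Keevash and Sudakov [8] studied this parameter as an approach to the conjecture. The latter proved that an $r$-free digraph has a feedback arc set of size at most $800\gamma(G)/r^2$. We prove a sharp inequality for $\gamma$.

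**Theorem 2.** *For $r\ge r_0$, every $r$-free digraph $G$ with $n$ vertices and minimum outdegree at least $d\ge1$ satisfies*
$$\gamma(G)\ge \frac{r(r-2)}2\cdot\frac{n}{n-1}\,d^2 .$$

Equality holds for the $d$-th power of the cycle of length $rd+1$. Theorem 2 implies Theorem 1: since $\gamma\le\binom n2-nd$, it gives $(n-1)^2-2d(n-1)\ge r(r-2)d^2$, and so $n-1\ge rd$. We do not compute $r_0$, and the proof says nothing about small $r$.

**Idea of the proof.** Suppose the vertices could be arranged on a circle with all arcs short and pointing forwards. A greedy path would then advance at least $d$ places per step, and counting the pairs joined by such paths would give $n\ge rd$.

The obstacle is that extremal digraphs can contain small extremal digraphs [3, 16]. A set of $m$ vertices with internal outdegree $\delta$ delays each path through it by $\delta$. On the other hand, it contains about $m^2/2-m\delta$ non-adjacent pairs. As in [6, 8], we use these pairs to pay for backward arcs. The constant $r(r-2)/2$ is exactly what is needed for the payment to cover the delay. Moreover, an error in this constant for the small sets causes at most half that error for the whole digraph. Iterating removes the error.

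## 2. Conventions and two growth lemmas

We choose constants in the order
$$1\ll K\ll M\ll 1/\theta\ll1/\eta\ll1/\epsilon\ll r,$$
each sufficiently large in terms of the preceding ones. The letter $C$ denotes absolute constants, independent of all these. Put $\Lambda=r(r-2)$ and $x^\pm=\max(\pm x,0)$.

Auxiliary digraphs may be infinite, but their outdegrees are finite. We write $B_t(u)=\{v:\operatorname{dist}(u,v)\le t\}$, and similarly $B_t(U)$ for a set $U$. Blowing up vertices into independent sets of twins preserves $r$-freeness.

We use two published results about finite digraphs.

* **[7]** If there are $n$ vertices and all outdegrees are at least $d>0$, there is a cycle of length at most $n/d+2500$.
* **[1]** If all outdegrees are positive, there is a cycle of length at most $2\sum_v1/d^+(v)$.

**Lemma 3.** *If a digraph has no cycle of length at most $t$, and all vertices of $B_{t-1}(u)$ have outdegree at least $d>0$, then $|B_t(u)|\ge(t-2501)d$.*

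*Proof.* We may assume $t\ge2$. In the subgraph induced by $B_t(u)$, add all arcs from the vertices at distance $\lfloor t\rfloor$ from $u$ to the outneighbours of $u$. The result has minimum outdegree at least $d$ and girth at least $\lfloor t\rfloor$. Apply [7]. ∎

**Lemma 4.** *In an $r$-free digraph let $\sqrt r\le t\le r$, $d^+(u)>q>0$ and $B=B_t(u)$. If at most $q/2$ vertices of $B$ have outdegree at most $q$, then*
$$t\le C\Big(\sum_{v\in B,\ d^+(v)>q}\frac1{d^+(v)}+\frac{|B|}{t^2q}\Big).$$

*Proof.* Delete the vertices of $B$ of outdegree at most $q$, and let $B'_i$ denote the balls about $u$ in what remains. Each vertex of $B'_{t-1}$ keeps at least half its outneighbours, so $|B'_{t/4}|\ge tq/10$ by Lemma 3. For some integer $i\in[t/2,t]$, the layer $B'_i\setminus B'_{i-1}$ has at most $3|B|/t$ vertices. Add all arcs from this layer to $B'_{t/4}$. The resulting digraph on $B'_i$ has girth at least $t/4$. Apply [1]. ∎

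## 3. The two inductive statements

Let $r^2/2\le\lambda\le\Lambda$. In a digraph $D$, let $F(s)$ be the number of vertices of outdegree at most $s$.

A *block* is a finite nonempty set $L$, with a parameter $\delta\ge0$ and an enumeration $v_0,v_1,\dots$ such that
$$d^+(v_j)\le\delta+\theta^2j\quad\text{for all }j.$$
Put $\Gamma(L)=|L|^2/2-\sum_{v\in L}d^+(v)$. Then
$$\Gamma(L)\ge(1-\theta^2)|L|^2/2-\delta|L|\ge-\delta^2.\tag{1}$$
The block is *full* if $\Gamma(L)\ge\lambda\delta^2/2$. It is *expansive* if $\sum_{v\in L}|B_{r/2}(v)\setminus L|\ge Kr^2\delta^2$. A block with $|L|\ge2r\delta$ is full, and a full block has $|L|\ge r\delta/2$.

**Statement $P(\lambda)$.** *Let $D$ be $r$-free and $\Delta,m>0$. Suppose that $F(s)\ge\max(s/2,\,Mrs^2/\Delta)$ for some $s\in(0,\Delta]$. Then $D$ has a block $(L,\delta)$ with $\delta\le\Delta$, all of whose vertices have outdegree at most $\Delta+\theta m$, such that one of the following holds:*

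* *(i) the block is full and $r\delta\le M^2m$;*
* *(ii) the block is expansive;*
* *(iii) $|L|\ge m$ and $r\delta\le M^2|L|$.*

Let $G$ be an $r$-free digraph with $n$ vertices and minimum outdegree at least $d\ge1$. Call $(G,d)$ *round* if $|n-rd|\le\epsilon n$ and there is a map $\pi:V(G)\to\mathbb R/\mathbb Z$ with two properties.

* **(R1)** Every interval of length $t\le1$ contains the images of between $(t-\epsilon)n$ and $(t+\epsilon)n$ vertices.
* **(R2)** If $\operatorname{dist}(u,v)\le tr$ and $t\le0.8$, then $\pi(v)-\pi(u)\in[-4\epsilon,t+4\epsilon]$ modulo $1$.

A vertex $v$ is *remote* if at most $\epsilon n/20$ vertices $u$ satisfy $\operatorname{dist}(u,v)<\epsilon r/2$.

**Statement $Q(\lambda)$.** *If $(G,d)$ is round and $T$ is its set of remote vertices, then*
$$n^2/2-|E(G)|\ge\lambda d^2/2+\epsilon^2n|T|.$$

**Proposition 5.** *$P(r^2/2)$ holds, and $Q(\lambda)$ implies $P(\lambda)$.*

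**Proposition 6.** *$P(\lambda)$ implies $Q((\lambda+\Lambda)/2)$.*

In both propositions, the lower bound required on $r$ does not depend on $\lambda$.

*Proof of Theorem 2.* The propositions give $P(\lambda)$ for a sequence of values of $\lambda$ tending to $\Lambda$. Apply it to $G$ with $s=n$, $m>n$ and $\Delta$ large. We obtain a full or expansive block with $\delta\ge d$.

Count the non-adjacent pairs inside $L$, together with the non-adjacent pairs $v,w$ with $v\in L$ and $w\in B_{r/2}(v)\setminus L$. No such $w$ sends an arc to $v$, so
$$\gamma(G)+n/2\ge\Gamma(L)+\sum_{v\in L}|B_{r/2}(v)\setminus L|\ge\lambda d^2/2,$$
using (1) in the expansive case. Hence $\gamma(G)+n/2\ge\Lambda d^2/2$.

Apply this inequality to the $k$-th lexicographic power of $G$. That digraph is $r$-free and has $n^k$ vertices. Its minimum outdegree is at least $d(n^k-1)/(n-1)$, and it has $\gamma(G)n^{k-1}(n^k-1)/(n-1)$ non-adjacent pairs. Divide by $n^{2k}$ and let $k\to\infty$. ∎

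## 4. Proof of Proposition 5

In this section, asymptotic notation refers to $r\to\infty$ with the other constants fixed, uniformly in $D$ and $\lambda$. Suppose that $D,\Delta,m$ form a counterexample to $P(\lambda)$.

### Step 1. Finding the scale

A sink would be a block of type (i), so there are no sinks. Also $F(s)<2rs$ for all integers $s\in[1,\Delta]$. Otherwise $2rs$ vertices of outdegree at most $s$ would form a block of type (i) or (iii).

Let $q$ be the minimum of $s^2/(2F(s))$ over the integers $s\in[1,\Delta]$ with $F(s)\ge s/2$, and let it be attained at $s_*$. The hypothesis gives $\delta_0:=Mrq\le\Delta$. By the choice of $q$,
$$F(s)\le\max\big(s/2,\ s^2/(2q)\big)\qquad(0\le s\le\Delta).\tag{2}$$
Call a vertex *tiny* if its outdegree is at most $q/2$. There are at most $q/4$ tiny vertices. By (2), any $k$ non-tiny vertices of outdegree at most $\Delta$ satisfy
$$\sum1/d^+(v)\le\sum_{j\le k}(qj)^{-1/2}\le2\sqrt{k/q}.\tag{3}$$

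We have $q\le s_*\le4rq$. So the non-tiny vertices of outdegree at most $s_*$ number between $s_*^2/(4q)$ and $8r^2q$. They form a block with parameter $s_*$, which cannot be expansive. Hence one of them, $u$, has $|B_{r/2}(u)|\le5Kr^2q$. Lemma 4, with $q/2$ in place of $q$, and (3) give
$$r\le C\big(\sqrt{F(\delta_0)/q}+Kr/M+K\big).$$
Therefore $F(\delta_0)\ge r^2q/M=r\delta_0/M^2$. Since there is no block of type (iii), $F(\delta_0)<m$, and so $r\delta_0\le M^2m$.

### Step 2. The candidate block

List vertices greedily in order of nondecreasing outdegree $d_0\le d_1\le\cdots$. Put
$$\delta=\max_{j<F(\delta_0)}(d_j-\theta^2j).$$
Let the maximum be attained at $j=x$, and put $d=d_x=\delta+\theta^2x$. Then $1\le\delta\le d\le\delta_0$ and $\delta+2\theta^2r\delta\le\Delta+\theta m$.

The first $\lceil2r\delta\rceil$ vertices cannot form a block with parameter $\delta$, since it would be of type (i). Let $L$ be the longest initial segment that is a block with parameter $\delta$, and put $y=|L|$. Then $F(\delta_0)\le y\le2r\delta$, and $L$ is neither full nor expansive. In particular, $y$, $r\delta$, $rd$ and $r^2q$ have the same order of magnitude.

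Vertices in $L$ have outdegree at most $2\theta^2y$, and vertices outside $L$ have outdegree greater than $\theta^2y$. Call a vertex *low* if its outdegree is less than $d$. There are at most $x\le d/\theta^2$ low vertices, and they include the tiny ones.

### Step 3. The block is nearly extremal

Let $U_0=\{v\in L:|B_{r/2}(v)|\le r^{1.1}d\}$. Since $L$ is not expansive, $|L\setminus U_0|=O(r^{0.9}d)$. Put $W=B_{r/4}(U_0)$, so that $|B_{r/4}(v)|\le r^{1.1}d$ for $v\in W$. Let $h=rd/\log r$ and $t_0=r^{0.99}$, and let $L_0\subseteq L$ be the set of vertices of outdegree at most $h$.

**(a)** *If $v\in W$ is not tiny and $t_0\le t\le r/4$, then $|B_t(v)\cap L_0|=\Omega(t^2d/r)$.*

To see this, put $k=|B_t(v)\cap L_0|$ and apply Lemma 4. By (3), the vertices of $L_0$ contribute at most $2\sqrt{k/q}+k/\delta_0=O(\sqrt{k/q})$. All other terms total $O(r^{0.2})$.

**(b)** *If $v\in W$ and $d^+(v)>h'\ge h$, then $B_{t_0}(v)$ contains at least $h'/2$ vertices of outdegree at most $h'$.*

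Otherwise, apply Lemma 3 to the subgraph induced by the vertices of outdegree greater than $h'$. It gives $|B_{t_0}(v)|\ge(t_0-2501)h'/2>r^{1.1}d$, a contradiction.

We now sharpen (a). Choose an integer $i\in[1,r/4]$ such that only $O(r^{-0.1}d)$ vertices of $L$ are at distance exactly $i$ from $U_0$. Let $A$ consist of the non-low vertices of $L_0\cap B_{i-1}(U_0)$. Then $|L_0\setminus A|=O(r^{0.9}d)$. Let $A_1$ be the set of low, non-tiny vertices of $W$.

Call $v\in A$ *deficient* if it has fewer than $(1-2/\log r)d$ outneighbours in $A$. If such a $v$ has an outneighbour outside $L_0$, then $|B_{t_0+1}(v)\cap A|\ge h/3$ by (b). If it does not, it has at least $d/\log r$ outneighbours in $A_1$. In either case $v$ reaches an $\Omega(1/\log r)$ fraction of $A$ or of $A_1$ by paths of positive length at most $t_0+1$.

Sample $\lceil\log^3r\rceil$ random vertices from $A$, and as many from $A_1$ if it is nonempty. For some outcome, all but $d/r$ deficient vertices reach a sampled vertex by such a path. Delete the exceptions from $A$ to obtain $A'$. By (a), each sampled vertex reaches a vertex of $A'$ within $t_0$ steps. Choose one such vertex for each sample and call it a *hub*.

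In $D[A']$, add an arc from each deficient vertex to a hub that it reaches by a walk of positive length at most $2t_0+1$. A path or cycle in the new digraph uses $O(\log^3r)$ new arcs. It therefore expands to a walk in $D$ that is only $o(r)$ longer. Now blow up each hub into $d$ twins. This adds $o(rd)$ vertices, and gives a digraph with girth at least $r-o(r)$ and minimum outdegree at least $(1-o(1))d$. Lemma 3 yields, for balls in $D$,
$$|B_t(u)\cap A'|\ge(t-o(r))d\qquad(u\in A',\ 0\le t\le r).\tag{4}$$

In particular $|L_0|\ge(1-o(1))rd$. Moreover,
$$\Gamma(L)=\sum_{j<y}\big(j+\tfrac12-d_j\big)\ge(1-o(1))\frac{|L_0|^2}2+\frac{|L_0|\,|L\setminus L_0|}{2}.$$
If $\lambda=r^2/2$, this makes $L$ full, a contradiction. **This proves $P(r^2/2)$.**

For general $\lambda$, compare the last display with $\Gamma(L)<r^2\delta^2/2$. We obtain
$$y=(1+o(1))rd,\qquad |A'|=(1-o(1))y,\qquad x=o(d).\tag{5}$$

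### Step 4. Positions on a circle

Put $\sigma(u,v)=\min(1,\operatorname{dist}(u,v)/r)$, and let $u,v,w$ be independent uniform vertices of $L$. By (4) and (5),
$$\Pr_v[\sigma(u,v)\le t]\ge t-o(1)\qquad(u\in A',\ 0\le t\le1).$$
On the other hand, $\sigma(u,v)+\sigma(v,u)\ge1$ whenever $u\ne v$. Comparing expectations gives two conclusions. First, $\sigma(u,v)+\sigma(v,u)=1+o(1)$ with probability $1-o(1)$. Second, for all but $o(y)$ vertices $u$, the distribution of $\sigma(u,v)$ is asymptotically uniform on $[0,1]$.

Let $\Sigma=\sigma(u,v)+\sigma(v,w)+\sigma(w,u)$. For distinct $u,v,w$, both $\Sigma$ and the reversed sum are at least $1$. So $1\le \Sigma\le2+o(1)$ with probability $1-o(1)$.

Given $v$, the variables $\sigma(u,v)$ and $\sigma(v,w)$ are independent, and for almost all $v$ the second has mean $1/2+o(1)$. Thus the three terms of $\Sigma$ are asymptotically uncorrelated, and
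$$\mathbb E(\Sigma-3/2)^2=3\cdot\tfrac1{12}+o(1)=\tfrac14+o(1).$$
It follows that $\Sigma$ is within $o(1)$ of $1$ or $2$ with probability $1-o(1)$.

Fix a suitable $w\in L$ and put $\pi(v)=\sigma(w,v)\bmod1$. Then $\pi$ is asymptotically uniform on $L$, and $\sigma(u,v)\equiv\pi(v)-\pi(u)+o(1)$ for almost all pairs. Hence there is $U\subseteq U_0$ with $|U|=(1-o(1))y$ and the following property. For $u\in U$ and $0\le t\le0.99$,
$$B_{tr}(u)\cap L\ \text{ and }\ \pi^{-1}[\pi(u),\pi(u)+t]\ \text{ differ in $o(y)$ vertices.}\tag{6}$$
If $u,u'\in U$ and $\operatorname{dist}(u,u')\le tr$ with $t\le0.9$, then $B_{0.05r}(u')\subseteq B_{(t+0.05)r}(u)$. So (6) gives
$$\pi(u')-\pi(u)\in[-o(1),t+o(1)].\tag{7}$$

Call the vertices of $B_{\epsilon r}(U)$ *shallow*. **Every shallow vertex lies in $L$.** Indeed, otherwise (b) with $h'=\theta^2y$ gives $|B_{2\epsilon r}(u)\cap L|\ge\theta^2y/2$ for some $u\in U$, contrary to (6).

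Let $Z_k$ be the set of vertices whose ball of radius $k$ contains only tiny vertices. All outneighbours of a vertex of $Z_{k+1}$ lie in $Z_k$, so $|Z_{k+1}|\le F(|Z_k|)\le|Z_k|/2$ by (2). Call a vertex *quick* if it is not in $Z_{\lceil\log_2r\rceil}$. At most $x/r$ vertices are not quick. By (a), every quick shallow vertex reaches $U$ within $2\epsilon r$ steps.

For each shallow $v\notin U$, redefine $\pi(v)$ to be $\pi(u)$ for some $u\in U$ with $\operatorname{dist}(u,v)\le\epsilon r$. This changes only $o(y)$ values. Suppose that $v,v'$ are shallow, $v'$ is quick, and $\operatorname{dist}(v,v')\le tr$ with $t\le0.8$. Take a vertex of $U\cap B_{2\epsilon r}(v')$, and apply (7) to it and to each of the vertices of $U$ that define $\pi(v)$ and $\pi(v')$. We get
$$\pi(v')-\pi(v)\in[-4\epsilon,t+4\epsilon].\tag{8}$$

### Step 5. Constructing a round digraph

Let $V_i$ be the set of vertices at distance exactly $i$ from $U$, and let $T_0$ be the union of the $V_i$ with $\epsilon r/2\le i\le\epsilon r$. Then $|T_0|=o(y)$. Choose three consecutive layers $V_i,V_{i+1},V_{i+2}$ in this range with total size
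$$z=O(|T_0|/r)=o(d).$$

Put $k=\lfloor r^{1/3}\rfloor$. Sample $k^2$ non-low vertices of $V_{i+1}$, if there are any, and call the sampled set $S$. A vertex of $V_i$ is *exceptional* if it has more than $z/k$ non-low outneighbours in $V_{i+1}$, but none in $S$. Each vertex is exceptional with probability at most $e^{-k}$, so we may assume that at most $z/k$ are.

Let $V'$ consist of $S$ and all non-low, non-exceptional vertices of $B_i(U)$. Then $V'\subseteq L$ and $|V'|=(1-o(1))y$. A vertex of $V'$ has at most $z$ non-low outneighbours outside $V'$. It has at most $2z/k$ of them unless it lies in $S$ or has an outneighbour in $S$. In particular, it has at least $d-x-z\ge d/2$ outneighbours in $V'$.

Let $x(v)$ be the number of quick, shallow, low vertices whose position is within $10\epsilon$ of $\pi(v)$. Give each $v\in V'$ the weight
$$1+\frac2d\Big(\frac{2z}k+\frac xr+x(v)\Big).$$
Add a further weight $z$ to each vertex of $S$, and to one outneighbour in $V'$ of each vertex of $S$.

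By (8), any two quick outneighbours of a vertex of $V'$ have positions within $10\epsilon$ of each other. So the added weight makes up for all lost outneighbours, and every outneighbourhood in $D[V']$ has weight at least $d$. The total added weight $\omega$ satisfies
$$\omega\le O(r^{2/3}z)+50\epsilon rx=o(y).$$

Clear denominators and blow up $D[V']$ according to these weights, scaling $d$ by the same factor. The result is round, by (5), (8) and the uniformity of $\pi$. All copies of vertices of $T_0\cap V'$ are remote, because $U$ carries a $1-o(1)$ fraction of the weight.

The inequality in $Q(\lambda)$ is homogeneous. Rescaling it gives
$$\frac{(|V'|+\omega)^2}2-|E(D[V'])|\ge\frac{\lambda d^2}2+\frac{\epsilon^2y}2|T_0\cap V'|.$$
Since vertices of $L$ have outdegree at most $2\theta^2y$, we also have
$$\Gamma(L)\ge\frac{|V'|^2}2-|E(D[V'])|-y(x+z)+\frac y2|L\setminus V'|.$$
Combining the two inequalities,
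$$\Gamma(L)\ge\frac{\lambda d^2}2+\frac{\epsilon^2y}2|T_0|-O(r^{2/3}yz)-101\epsilon rxy .$$
The second term is at least the third, since $z=O(|T_0|/r)$. Also
$$\lambda d^2/2\ge\lambda\delta^2/2+\lambda\delta\theta^2x\ge\lambda\delta^2/2+\theta^2rxy/4 .$$
As $\epsilon\ll\theta$, the block $L$ is full. This contradiction proves Proposition 5. ∎

## 5. Ordering a round digraph

Sections 5–7 prove Proposition 6. Assume $P(\lambda)$, and let $(G,d)$ be round, with remote set $T$. **From now on all implied constants are absolute.**

We unroll $G$ along the real line. The digraph $\tilde G$ has the vertices $(v,p)$ with $p\in\mathbb R$ and $p\equiv\pi(v)\pmod 1$. It has an arc from $(u,p)$ to $(v,p')$ when $uv\in E(G)$ and $|p'-p|\le5\epsilon$. We write $p(\cdot)$ for the second coordinate, and $\tau$ for the automorphism that increases it by $1$.

By (R2) and induction on the length, a walk of length $tr\le0.8r$ changes $p$ by an amount in $[-4\epsilon,t+4\epsilon]$. No walk of positive length at most $r$ goes from $u$ to $u$ or to $\tau u$.

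### Removing blocks

Start with $Y=\{p\le0\}$ and repeatedly remove a block of $\tilde G[Y]$. We regard all vertices outside $Y$ as removed, and call outdegrees in $\tilde G[Y]$ *inner degrees*. Put $z=\max_Yp$ and $Z(w)=\{v\in Y:p(v)\ge z-w\}$.

**Claim.** *Let $10\epsilon\le w\le11\eta$ and $q=Kwd/r$. If $|Z(w)|>q$, then for some $s\in[q,rq]$ more than $s^2/(2q)$ vertices of $Z(2w)$ have inner degree at most $s$.*

*Proof.* Suppose not. Then some $u\in Z(w)$ has inner degree greater than $q$. Its ball $B$ of radius $r/2$ in $\tilde G[Y]$ lies in $Z(2w)$, so $|B|\le3wn\le4r^2q/K$. Estimating as in (3), Lemma 4 gives
$$r\le C\big(\sqrt{|B|/q}+|B|/(rq)\big)\le Cr/\sqrt K,$$
a contradiction. ∎

Call the current step *late* if some removed vertex has $p\le z-10\eta$.

*At a late step*, take $w=10\epsilon$ and $q=Kwd/r$.

* If $|Z(w)|>q$, remove the set given by the Claim, with parameter $\delta=s$. Charge $r^2\delta^2$ equally to its vertices.
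* Otherwise remove $Z(5\epsilon)$, with parameter $\delta=|Z(10\epsilon)|$. Charge $r^2\delta^2$ equally to the vertices of $Z(10\epsilon)$.

In both cases the inner degrees in the removed set are at most $\delta\le\theta d$. The second operation lowers $z$ by more than $5\epsilon$. Hence each vertex is charged at most three times, and its total charge is $O(K\epsilon n)$.

*At any other step*, take $w=11\eta$. By (R1), $|Z(w)|\ge\eta n/2>q$. The Claim verifies the hypothesis of $P(\lambda)$ for $\tilde G[Y]$ with $\Delta=\theta d$ and $m=4d$. Remove the resulting block. Its vertices have inner degree at most $5\theta d$, so each has an outneighbour that was removed earlier.

Thus at every step the removed block lies in $Z(11\eta)$, and its inner degrees are at most $5\theta d$. It follows that only finitely many sets $Y$ occur, up to powers of $\tau$. So some $Y$ is later followed by $\tau^{-k}Y$, with $k\ge1$. Repeat the intervening steps periodically in both directions. This partitions $\tilde G$ into blocks.

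Order the vertices so that blocks removed earlier come later, and list each block in the reverse of its enumeration. Use this order to identify $V(\tilde G)$ with $\mathbb Z$. Then $\tau^k$ is translation by $kn$.

**Sums and integrals of periodic quantities will be taken over one period and divided by $k$.** For example, $\sum_u1=n$ and $\sum_u(\tau u-u)=n^2$.

Let $\bar v$ be the last vertex of the block containing $v$, and put $j(v)=\bar v-v$. If $u\le\bar v$, then $p(u)\le p(v)+11\eta$. Together with (R1), this gives
$$v-u=(p(v)-p(u))n+O(\eta n)\tag{9}$$
whenever $|v-u|\le2n$ or $|p(v)-p(u)|\le2$.

Call the blocks obtained from alternative (i) *main*, and all others *auxiliary*. **Double the parameter of every auxiliary block**, and write $\delta(v)$ for the resulting parameter of the block containing $v$. Put
$$N=\tfrac12\sum_{\rm main}\delta^2,\qquad N'=\tfrac12\sum_{\rm auxiliary}\delta^2,\qquad \mathcal E=|E(G)|-nd .$$

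### Greedy paths

For a vertex $u$, let $u_0=u$, and let $u_t$ be the last outneighbour of $u_{t-1}$. Step $t$ *covers* the interval $(\bar u_{t-1},\bar u_t]$. The outneighbours of $u_{t-1}$ in this interval form the *front* of the step, and the other vertices of the interval are its *holes*.

Every front has at least $(1-5\theta)d$ vertices. With (9), this shows that a vertex $v$ covered at a step $t\le0.8r$ satisfies
$$v-u=td+O(\theta n).\tag{10}$$

Let $h_1(u)$ be the number of holes at step $1$. For $t\ge2$, define $h_t(u)$ by
$$\bar u_t=\bar u_{t-1}+d-\delta(u_{t-1})-\theta^2j(u_{t-1})+h_t(u).\tag{11}$$
By the definition of a block, $h_t(u)$ is at least the number of holes at step $t$. In particular $h_t(u)\ge j(u_t)$. If $t\ge2$ and $u_{t-1}$ lies in an auxiliary block, then also $h_t(u)\ge\delta(u_{t-1})/2$. Put
$$H_t=\sum_uh_t(u),\qquad H=\sum_{t\le\lceil r/2\rceil}H_t .$$

**Lemma 7.** *We have $r^2N\le4M^2dn$, $\ r^2N'\le6H/K$, and $H\ge\epsilon n|T|/20$.*

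*Proof.* A main block has $r^2\delta^2/2\le r\delta|L|\le4M^2d|L|$, which gives the first bound. For the second, we show that $\sum r^2\delta^2\le H/K$ for each of the three kinds of auxiliary block, using the undoubled parameters.

*Blocks of type (ii).* Let $v\in L$ and $w\in B_{r/2}(v)\setminus L$, where the ball is taken in $\tilde G[Y]$. Then $w$ lies in an earlier block, and $v-w=O(\eta n)$. So the path from $w$ covers $v$ within $r/2$ steps. Since $\tilde G$ is $r$-free, $v$ is a hole of this path. Thus $H\ge\sum Kr^2\delta^2$.

*Blocks of type (iii).* Here $4d\le|L|\le12\eta n$, so $r^2\delta^2\le12M^4\eta n|L|$. By (10), at least $n/5$ paths cover $L$ at a step $t\in[2,r/2]$. By (11), $h_t(u)$ is at least three quarters of the total size of the blocks of this type covered at that step. Thus $H\ge\frac n{10}\sum|L|$, which suffices.

*Blocks removed at late steps.* Suppose that $v$ is charged at a late step, so that $p(v)\ge z-20\epsilon$. Every removed vertex has at least $d/2$ removed outneighbours. Apply Lemma 3 within the removed set, with radius $4\eta r$, to a removed vertex with $p\le z-10\eta$. We obtain at least $\eta n$ removed vertices with $p\le z-5\eta$.

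These vertices come after $\bar v$, within $O(\eta n)$ places of $v$, and none is reachable from $v$ in $0.8r$ steps. So they are holes of the path from $v$. Therefore the total charge is $O(K\epsilon/\eta)H\le H/K$.

Finally, let $v$ be a lift of a remote vertex. Consider the $\lfloor\epsilon rd/8\rfloor$ vertices immediately before its block. By (9) they project to distinct vertices of $G$. Their paths cover $v$ in fewer than $\epsilon r/2$ steps. Hence $v$ is a hole for all but $\epsilon n/20$ of these paths, and so for at least $\epsilon n/20$ of them. ∎

## 6. How far the greedy paths travel

Put $y_t(u)=\bar u_t-\theta j(u_t)$, which is an increasing function of $u_t$. For $t\ge1$, (11) gives
$$y_{t+1}(u)\ge\bar u_t+d-\delta(u_t)-\theta^2j(u_t)+(1-\theta)h_{t+1}(u).\tag{12}$$

We also allow a path to be *stopped* at a step $\kappa>\lceil r/2\rceil$. This means that we replace $h_\kappa(u)$ by some number in $[0,h_\kappa(u)]$ and set
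$$y_\kappa(u)=\bar u_{\kappa-1}+d-\delta(u_{\kappa-1})-\theta^2j(u_{\kappa-1})+h_\kappa(u).$$
For $t>\kappa$ we then set $h_t(u)=0$ and $y_t(u)=y_{t-1}(u)+d$. These choices must be periodic in $u$. They do not affect $H$.

**Lemma 8.** *Let $a\in[0.3r,0.7r]$ be an integer, let $\rho\in[0.99r,1.01r]$, and put $\alpha_t=(\rho-a)/(\rho-t)$. With or without stopping,*
$$\sum_u\big(y_a(u)-u+\tfrac12-ad\big)\ge\Theta_a+\sum_{t\le a}(\alpha_t-C\theta)H_t ,$$
*where, for an absolute constant $C_0$,*
$$\Theta_a=\alpha_1\big(\mathcal E+(\lambda+1)N\big)-aN-(a-1)\rho N-C_0r^2N' .$$

*Proof.* For $1\le t\le a$ define
$$\psi_t(w)=\alpha_tw^+-\frac at\,w^- .$$
These functions are increasing and concave, $\psi_t\le\psi_{t+1}$, and $\psi_a(w)=w$. Also $0.29\le\alpha_t\le1$.

A *labelling* of the paths is a bijection $\ell:\mathbb Z\to\mathbb Z$ that commutes with translation by $kn$ and has $\sum_u(\ell(u)-u)=0$. Given a labelling, associate each real $x\in(\ell(u)-1,\ell(u)]$ with the path from $u$, and put $w_t(x)=y_t(u)-x-td$.

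Let $\Psi_t$ be the maximum of $\int\psi_t(w_t(x))\,dx$ over all labellings. By concavity, swapping two adjacent labels whose values of $y_t$ are out of order does not decrease the integral. So the maximum is attained by a *sorted* labelling, in which $y_t$ is nondecreasing in $x$. The left side of the lemma equals $\Psi_a$.

**From time $t$ to time $t+1$.** Let $1\le t<a$, and use a labelling sorted at time $t$. Paths already stopped cause no loss, because $\psi_t\le\psi_{t+1}$.

Consider the other paths that lie at time $t$ in one block, with last vertex $e$ and parameter $\delta$. Parametrize them by $\xi=e-x-td$, which ranges over a set $\Xi$. Their value $j=j(u_t)$ is nondecreasing in $\xi$. Ignoring the last term of (12), the loss at $\xi$ is
$$\phi(\xi)=\psi_t(\xi-\theta j)-\psi_{t+1}(\xi-\delta-\theta^2j).$$
Call the block *short* if $\Xi$ contains less than half of the interval $[2\delta,r\delta/10]$. We claim that
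$$\int_\Xi\phi^+\le\frac{\rho\delta^2}2+\theta\int_\Xi j-\frac{r\delta^2}{200}\mathbf 1_{\rm short}.\tag{13}$$

Let $g(\xi)=\psi_t(\xi)-\psi_{t+1}(\xi-\delta)$. Its positive part is supported on $[-t\delta,(\rho-t)\delta]$. It interpolates linearly between the values
$$g(-t\delta)=0,\quad g(0)=\frac{a\delta}{t+1},\quad g(\delta)=\alpha_t\delta,\quad g((\rho-t)\delta)=0 .$$
Hence $\int_{\mathbb R}g^+=\rho\delta^2/2$, and $g\ge\delta/6$ on $[2\delta,r\delta/10]$.

If $\theta j\ge2\delta$, then $\phi\le0$. Otherwise:

* $\phi\le g$ for $\xi\le0$;
* $\phi\le g+r\theta^2j$ for $0\le\xi\le2\delta$;
* $\phi\le g+\theta^2j$ for $\xi\ge2\delta$.

Let $J$ be the supremum of $\min(j,2\delta/\theta)$ on $\Xi\cap[0,2\delta]$, or $0$ if this set is empty. Then
$$\int_\Xi\phi^+\le\int_\Xi g^++\theta^2\int_\Xi j+2r\delta\theta^2J .$$
If the block is not short, monotonicity gives $\int_\Xi j\ge Jr\delta/25$. So the last term is at most $50\theta^2\int_\Xi j$. If the block is short, then $\int_\Xi g^+\le\rho\delta^2/2-r\delta^2/150$, and the last term is at most $4\theta r\delta^2$. This proves (13).

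Sum (13) over the blocks and restore the last term of (12). We get
$$\Psi_{t+1}\ge\Psi_t-\rho(N+N')-\theta H_t+(1-\theta)\alpha_{t+1}H_{t+1}+R_t,\tag{14}$$
where
$$R_t=\int\phi^-+\frac r{200}\sum_{\rm short}\delta^2\ \ge0 .$$

**The first step.** Use a labelling sorted at time $1$. Then
$$\Psi_1=\alpha_1\int w_1-(a-\alpha_1)\int w_1^- .\tag{15}$$
The difference $\bar u_1-u$ equals $j(u)+d^+(u)+h_1(u)$ minus the inner degree of $u$ at its removal. Summing block by block and using (1),
$$\int w_1\ge\mathcal E+\sum_L\Gamma(L)+(1-\theta)H_1\ge\mathcal E+\lambda N-2N'+(1-\theta)H_1 .\tag{16}$$
It remains to prove
$$\int w_1^-\le N+CN'+\frac{C\theta}r(H_1+R_1).\tag{17}$$
Indeed, (14)–(17) imply the lemma, because the term $R_1$ in (14) absorbs the loss $C\theta R_1$ coming from (17).

**Proof of (17).** Regard blocks as half-open real intervals. On a block with right end $e$ and parameter $\delta$, put
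$$\beta(x)=e-\delta-\theta^2(e-x).$$
Thus $\beta(x)\ge x-\delta$, and $\beta(x)\ge x$ when $e-x\ge2\delta$. On a main block, $\beta$ is at least the left end of the block, since $|L|\ge r\delta/2$.

Let $v(x)$ and $y(x)$ be the values of $u_1$ and $y_1(u)$ for the path associated with $x$. We have $u_1\ge d+\beta(u)$ for every $u$. A labelling sends some $u\ge\lceil x\rceil$ to a label at most $\lceil x\rceil$. Since our labelling is sorted,
$$y(x)\ge v(x)\ge d+\inf_{x'\ge x}\beta(x').\tag{18}$$

Let $\beta^*(x)$ be the same infimum restricted to points of auxiliary blocks. A given auxiliary block can make $x-\beta^*(x)$ positive only for $x\in(e-3\delta,e]$, and then by at most $\delta$. Hence
$$\int(x-\beta^*(x))^+\,dx\le6N'.\tag{19}$$
Outside the intervals $I=(e-2\delta,e]$ of the main blocks, (18) gives $w_1^-\le(x-\beta^*)^+$.

Now fix a main block with $\delta>0$. The function $\beta^*$ is constant on it. If $\beta^*<e-\delta$, then
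$$\int_Iw_1^-\le2\delta^2+\int_I(x-\beta^*)^+\le5\int_I(x-\beta^*)^+ ,$$
which is accounted for by (19). We may therefore assume $\beta^*\ge e-\delta$, so that $v(x)\ge d+\beta(x)$ throughout the block. Put
$$x_1=e-2\delta,\qquad x_2=e-r\delta/200,\qquad\omega=(e-\delta+d-y(x_1))^+\le2\theta^2\delta .$$
By monotonicity,
$$w_1^-(x)\le(\delta+\omega-(e-x))^+\qquad(x\in I).\tag{20}$$
The right side has integral at most $\delta^2/2+2\delta\omega$. The terms $\delta^2/2$ sum to at most $N$, so we must account for $2\delta\omega$ when $\omega>0$. Let $e'$ be the last vertex of the block containing $v(x_1)$. Then
$$\omega=(e-\delta+d-e')+\theta j(v(x_1)).$$

*Case 1: $\theta j(v(x_1))\ge\omega/2$, and $v(x_1)$ and $v(x_2)$ lie in the same block.* Then $\int_{x_2}^{x_1}j(v(x))\,dx\ge r\delta\omega/(500\theta)$. The intervals $[x_2,x_1]$ of different main blocks are disjoint. So the blocks in this case satisfy $\sum\delta\omega\le500\theta H_1/r$.

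*Case 2: otherwise.* Let $I'=(e-\omega/(8\theta^2),e]$, which has length at most $\delta/4$. For $x\in I'$, the vertex $v(x)$ lies in a later block than $v(x_2)$. This is clear if $v(x_1)$ does. If $v(x_1)$ does not, then
$$e'\le e-\delta+d-\omega/2<d+\beta(x)\le v(x).$$

Suppose that $w_1\ge-\delta/2$ on at least half of $I'$. At those points (20) improves by at least $\delta/4$, which saves more than $2\delta\omega$.

Otherwise, *mark* the points of $I'$ where $w_1<-\delta/2$, giving them weight $\delta$ per unit length. Their total weight is at least $\delta\omega/(16\theta^2)$. It now suffices to show that the total marked weight, over all main blocks, is at most $CR_1/r$.

At a marked point $x$, the variables $\xi,j$ for time $1$ satisfy $\xi-j\ge-\delta$ and $\xi-\theta j<-\delta/2$. Hence $\xi\in[-\delta,0]$. Let $\delta'=\delta(v(x))$.

* If $\delta'\le\delta/4$, then $\phi\le\frac a2(w_1+\delta')\le-a\delta/8$. These points have total weight at most $(8/a)\int\phi^-$.
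* If $\delta'>\delta/4$, the block containing $v(x)$ is short. Indeed, every point associated with it exceeds $x_2$, so its value of $\xi$ is at most $r\delta/200<r\delta'/50$. The marked points of this kind associated with that block all have $\xi\in[-4\delta',0]$. Their total weight is at most $16\delta'^2$.

Both contributions are at most $CR_1/r$. This proves (17) and the lemma. ∎

## 7. Closing the circle

Put $s=n-rd$ and $\rho=r(1+2s/n)$. For integers $a,b\in[0.3r,0.7r]$ with $a+b=r$, the quantity
$$X=ns-\Theta_a-\Theta_b$$
does not depend on the choice of $a$ and $b$.

**Lemma 9.** $X\ge H/5$.

*Proof.* For a vertex $u$, let $A_b(u)=\{v:\bar v_b\ge\tau u\}$. Let $c_b(u)$ be the unique integer $c$ for which
$$|A_b(u)\cap(-\infty,c]|=|(c,\infty)\setminus A_b(u)|.$$
Denote this common size by $I_b(u)$, and put $I_b=\sum_uI_b(u)$. Thus $I_b$ measures how far the map $v\mapsto\bar v_b$ is from being monotone.

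We have $\tau u-1-c_b(u)=|\{v:v<\tau u\le\bar v_b\}|$. Summing over $u$ gives
$$\sum_u(c_b(u)-u)=n^2-n-\sum_v(\bar v_b-v).$$
Apply Lemma 8 to $b$ without stopping, using $\bar v_b\ge y_b(v)$, and apply it to $a$. We obtain
$$X\ge\sum_u\big(c_b(u)-y_a(u)\big)+\sum_{t\le a}(\alpha_t-C\theta)H_t.\tag{21}$$

By (9) and (10), $c_b(u)$ and all elements of $A_b(u)$ are at least $u+ad-O(\theta n)$. Since there is no walk of length at most $r$ from $u$ to $\tau u$, we also have:

> $(\ast)$ If $v\in A_b(u)$ lies in one of the first $a$ fronts of $u$, then $\tau u$ is a hole of the path from $v$, at a step in $[b-C\theta r,b]$.

**The balanced split.** Take $a=\lceil r/2\rceil$ and $b=b_0=\lfloor r/2\rfloor$, without stopping. Let $\chi(u)=|A_b(u)\cap(-\infty,\bar u_a]|$. Each vertex counted here is a hole of $u$ or is as in $(\ast)$. So $\sum_u\chi(u)\le2H$.

Write $c=c_b(u)$. The definition of $c$ gives $I_b(u)\le\chi(u)+(c-\bar u_a)^+$ and $(\bar u_a-c)^+\le\chi(u)$. Hence $I_b(u)\le2\chi(u)+c-y_a(u)$, and (21) yields
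$$I_{b_0}\le X+4H.\tag{22}$$

**Earlier times.** Let $f_t(v)=\bar v_t$, and let $f_t^*$ be its nondecreasing rearrangement by a sorted labelling. Summing over level sets gives $I_t=\frac12\sum_v|f_t(v)-f_t^*(v)|$. Rearrangement commutes with increasing maps and does not increase $\ell^1$ distances.

For the last vertex $e$ of a block, put $\varphi(e)=e+d-\delta(e)$ if the block is main, and $\varphi(e)=e+d$ otherwise. Main blocks have size at least $r\delta/2$, so
$$\varphi(e')-\varphi(e)\ge(1-2/r)(e'-e)\qquad(e'>e).$$
By (11) and the bounds following it, $|f_{t+1}(v)-\varphi(f_t(v))|\le h_t(v)+h_{t+1}(v)$. Therefore
$$I_{t+1}\ge(1-2/r)I_t-H_t-H_{t+1}.$$
Together with (22), this gives
$$I_b\le2X+12H\qquad(0.3r\le b\le0.4r).\tag{23}$$

**An unbalanced split.** Let $k(u)$ be the number of vertices of $A_b(u)$ in the first $a=r-b$ fronts of $u$. By $(\ast)$ and averaging, we can choose $b\in[0.3r,0.4r]$ with
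$$\sum_uk(u)\le C\theta H .$$

Write $c=c_b(u)$. Stop the path from $u$ at the first step $\kappa\le a$ with $\bar u_\kappa>c$, if there is one. Let the new value of $h_\kappa(u)$ be the number of holes of that step that are at most $c$. By (10), $\kappa\ge a-C\theta r$, so this stopping is allowed.

An unstopped path has $y_a(u)\le c$. For a stopped path, $y_\kappa(u)-c$ is at most the number of vertices beyond $c$ in the front of step $\kappa$. Each later front lies beyond $c$ and has at least $(1-5\theta)d$ vertices. The first $a$ fronts contain at most $I_b(u)+k(u)$ vertices beyond $c$. Hence
$$y_a(u)-c\le(1+6\theta)\big(I_b(u)+k(u)\big).\tag{24}$$

Moreover, a stopped path covers all of $A_b(u)\cap(-\infty,c]$ at steps in $[a-C\theta r,\kappa]$. All but $k(u)$ of these vertices are holes, so
$$\sum_{a-C\theta r\le t\le a}h_t(u)\ge I_b(u)-k(u).\tag{25}$$

In (21), the coefficient of $H_t$ is $1-O(\theta)$ for the steps appearing in (25). It is at least $1/4$ for all steps. Substituting (24) and (25), the terms $I_b(u)$ cancel up to a factor $O(\theta)$, and we get
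$$X\ge H/4-C\theta I_b-3\sum_uk(u).$$
Now (23) and the choice of $b$ give $X\ge H/5$. ∎

*Proof of Proposition 6.* By Lemma 7, $2C_0r^2N'\le H/10$ and $H\ge\epsilon n|T|/20$. So Lemma 9 gives
$$ns\ge\frac{2\rho-r}{\rho-1}\big(\mathcal E+(\lambda+1)N\big)-\big(r+(r-2)\rho\big)N+\frac{\epsilon n|T|}{200}.$$
Put $Z=\mathcal E-(\Lambda-\lambda)N+\epsilon^2n|T|$. We use $\Lambda+1=(r-1)^2$ and the identity
$$(2\rho-r)(r-1)^2-(\rho-1)\big(r+(r-2)\rho\big)=-(r-2)(\rho-r)^2 .$$
Rearranging,
$$Z\le\frac{\rho-1}{2\rho-r}\,ns+\frac{r-2}{2\rho-r}(\rho-r)^2N
=\frac{r-1}r\,ns-\frac{r-2}{2\rho-r}\Big(2-\frac{4r^2N}{n^2}\Big)s^2 .$$
By Lemma 7, $r^2N/n^2\le5M^2/r$. Therefore
$$Z\le\frac{r-1}r\,ns-s^2\le(r-1)ds+\frac{s^2}2=\frac{n^2}2-nd-\frac{\Lambda d^2}2 .$$
Equivalently,
$$\frac{n^2}2-|E(G)|\ge\frac{\Lambda d^2}2-(\Lambda-\lambda)N+\epsilon^2n|T| .$$
Lemma 7 also gives $N\le d^2/4$, so $Q((\lambda+\Lambda)/2)$ follows. ∎

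This completes the proofs of Theorems 1 and 2.
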